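\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,mathtools}
\usepackage{times}

\numberwithin{equation}{section}

\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\renewcommand{\Re}{\operatorname{Re}}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\ccrit}{c_{\mathrm{crit}}}
\newcommand{\copt}{c_{\mathrm{opt}}}

\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
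\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{A linear bound in the subspace perturbation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A self-adjoint operator whose spectrum consists of two parts at distance $d$ is perturbed by a self-adjoint operator $V$ with
$\norm{V}<d/2$. It is shown that the associated spectral subspaces turn by an angle of at most $\frac{\pi}{2}\norm{V}/d$, and that
this value is attained. The proof rests on counting the sign changes of a periodic function.

This gives a short, self-contained proof of the main theorem of Seelmann in [J.\ Anal.\ Math.\ \textbf{135} (2018), 313--343],
with no iteration, no optimization, and no Sylvester equation. It also confirms the conjectured value $1/2$ of the optimal constant
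in the subspace perturbation problem.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and the main result}\label{sec:intro}

Consider a self-adjoint operator $A$, bounded or not, on a separable Hilbert space $\cH$, and suppose that
\begin{equation}\label{eq:sep}
 \spec(A)=\sigma\cup\Sigma\,,\qquad d:=\dist(\sigma,\Sigma)>0\,.
\end{equation}
We write $\cO_r(\Delta)$ for the open $r$-neighbourhood of a set $\Delta\subset\R$ and $\EE_A$ for the spectral measure of $A$. For
every bounded self-adjoint operator $V$ on $\cH$ one has
\begin{equation}\label{eq:incl}
 \spec(A+V)\subset\bigl\{\lambda\in\R\bigm|\dist(\lambda,\spec(A))\le\norm{V}\bigr\}\,,
\end{equation}
see \cite[Theorem V.4.10]{Kato}. Hence, as long as $\norm{V}<d/2$, the spectrum of $A+V$ still falls into two separated parts, one
in $\cO_{d/2}(\sigma)$ and one in $\cO_{d/2}(\Sigma)$. How far the spectral subspaces have moved is measured by the
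\emph{maximal angle}
\begin{equation}\label{eq:theta}
 \theta:=\arcsin\norm[\big]{\EE_A(\sigma)-\EE_{A+V}\bigl(\cO_{d/2}(\sigma)\bigr)}\,.
\end{equation}
The subspace perturbation problem asks for the following two objects, both independent of $A$ and $V$:
\begin{enumerate}
 \renewcommand{\theenumi}{\roman{enumi}}
 \item the largest constant $\copt\le\frac12$ such that $\norm{V}<\copt\,d$ forces $\theta<\frac{\pi}{2}$;
 \item the smallest function $f$ on $[0,\copt)$ such that $\theta\le f(\norm{V}/d)$.
\end{enumerate}

When the convex hull of one of the sets $\sigma$, $\Sigma$ does not meet the other set, the answers are $\frac12$ and
$\frac12\arcsin(2x)$, by the Davis--Kahan $\sin2\Theta$ theorem \cite{DK70}; see \cite[Remark 2.9]{Seel14}. With nothing assumed
beyond \eqref{eq:sep}, Kostrykin, Makarov, and Motovilov \cite{KMM03} obtained $\copt\ge\frac{2}{2+\pi}=0.3889\ldots$ Makarov and
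Seelmann \cite{MS10} raised this to $\sinh(1)/\ee=0.4323\ldots$, and Albeverio and Motovilov \cite{AM13} to $0.4541\ldots$ The
value $\copt=\frac12$ has been conjectured, see \cite{AM13}. The strongest result that we know of is due to Seelmann
\cite[Theorem 1]{Seel18}. It says that
\[
 \copt\ge\ccrit:=\frac12-\frac12\Bigl(1-\frac{\sqrt3}{\pi}\Bigr)^3=0.4548\ldots
\]
and that $f\le N$ on $[0,\ccrit)$, where
\begin{equation}\label{eq:N}
 N(x):=
 \begin{cases}
  \frac12\arcsin(\pi x)\,, & 0\le x\le x_1\,,\\[0.1cm]
  \arcsin\sqrt{\frac{2\pi^2x-4}{\pi^2-4}}\,, & x_1<x<x_2\,,\\[0.15cm]
  \arcsin\bigl(\frac{\pi}{2}(1-\sqrt{1-2x}\,)\bigr)\,, & x_2\le x\le\kappa\,,\\[0.1cm]
  \frac32\arcsin\bigl(\frac{\pi}{2}(1-\sqrt[3]{1-2x}\,)\bigr)\,, & \kappa<x\le\ccrit\,.
 \end{cases}
\end{equation}
Here and below,
\[
 x_1:=\frac{4}{\pi^2+4}\,,\qquad x_2:=4\,\frac{\pi^2-2}{\pi^4}\,,\qquad x_3:=2\,\frac{\pi-1}{\pi^2}\,,
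\]
so that $x_1<x_2<\frac13<x_3<\ccrit$, and $\kappa\in(0,x_3]$ is determined by
\begin{equation}\label{eq:kappa}
 \arcsin\Bigl(\frac{\pi}{2}\bigl(1-\sqrt{1-2\kappa}\,\bigr)\Bigr)
 =\frac32\arcsin\Bigl(\frac{\pi}{2}\bigl(1-\sqrt[3]{1-2\kappa}\,\bigr)\Bigr)\,.
\end{equation}

We reach this result by way of a stronger one, which turns out to be easier to prove.

\begin{introtheorem}\label{thm:main}
 Suppose that the self-adjoint operator $A$ satisfies \eqref{eq:sep} and that $V$ is bounded and self-adjoint with $\norm{V}<d/2$.
 Then the maximal angle \eqref{eq:theta} obeys
 \begin{equation}\label{eq:main}
  \theta\le\frac{\pi}{2}\,\frac{\norm{V}}{d}<\frac{\pi}{4}\,.
 \end{equation}
\end{introtheorem}

The graph of $N$ lies above the line $x\mapsto\frac{\pi}{2}x$. Together with some calculus for the explicit function $N$, this
gives Seelmann's theorem in full.

\begin{introcorollary}[{\cite[Theorem 1]{Seel18}}]\label{cor:main}
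 Equation \eqref{eq:kappa} has exactly one solution $\kappa$ in $(0,x_3]$, and $x_2<\kappa<x_3$. Formula \eqref{eq:N} defines a
 continuous, strictly increasing function from $[0,\ccrit]$ onto $[0,\frac{\pi}{2}]$, which is of class $C^1$ on
 $(0,\ccrit)\setminus\{\kappa\}$. For $A$ and $V$ as in Theorem \ref{thm:main} with $\norm{V}<\ccrit\,d$ one has
 \[
  \theta\le N\Bigl(\frac{\norm{V}}{d}\Bigr)<\frac{\pi}{2}\,.
 \]
\end{introcorollary}

The first inequality in \eqref{eq:main} can be an equality for every value of $\norm{V}/d$ in $[0,\frac12)$, see Remark
\ref{rem:sharp}. Problems (i) and (ii) therefore have the answers
\[
 \copt=\frac12\qquad\text{and}\qquad f(x)=\frac{\pi}{2}\,x\,.
\]

Let us compare the proofs. The argument in \cite{Seel18}, which refines that of \cite{AM13} and is also followed in the extensions
\cite{Seel19,Seel20}, has four stages. The first is the bound
\begin{equation}\label{eq:BDM}
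 \norm{\EE_A(\alpha)\EE_{A+V}(\beta)}\le\frac{\pi}{2}\,\frac{\norm{V}}{\dist(\alpha,\beta)}
\end{equation}
for Borel sets $\alpha,\beta\subset\R$. It comes from the solution of the Sylvester equation in terms of unitary groups by Bhatia,
Davis, and McIntosh \cite{BDM83}, combined with an extremal problem for Fourier transforms solved by Sz.-Nagy and Strausz, see
\cite{SzN53}. Second, a reflection and a continuity argument turn \eqref{eq:BDM} into $\theta\le\frac12\arcsin(\pi\norm{V}/d)$ for
$\norm{V}\le d/\pi$, see \cite[Corollary 2]{Seel14}. Third, a larger perturbation is cut into pieces, and the resulting angles are
added by means of the triangle inequality for the maximal angle \cite{Brown93}. Fourth, the pieces are chosen. Much of
\cite{Seel18} serves to show that the choice is optimal. As is pointed out there, this is not needed for the estimate itself, for
which it is enough to exhibit suitable partitions. That shortened version is the simplest earlier proof known to us.

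Our observation is that \eqref{eq:BDM} stays true when its left-hand side is replaced by its arcsine, and that this has a direct
elementary proof. The second stage, which we take over from \cite[Section 7]{DK70} and \cite[Section 2]{Seel14}, then covers all
$\norm{V}<d/2$ at once, and the third and fourth stages disappear. None of the results in the preceding paragraph is assumed: from
operator theory we use only the spectral theorem and \eqref{eq:incl}.

Section \ref{sec:arcsine} contains the improved form of \eqref{eq:BDM}. Theorem \ref{thm:main} and Corollary \ref{cor:main} are
derived from it in Section \ref{sec:proof}. The assertions on $\kappa$ and on the regularity of $N$, which play no role in Theorem
\ref{thm:main}, are checked in Appendix \ref{app:N}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An inequality of Bohr type}\label{sec:arcsine}

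Let $\psi$ be a real $2\pi$-periodic function with Lipschitz constant $L$. Bohr's inequality \cite{Bohr35} states that
$\abs{\psi}\le\frac{\pi L}{2n}$ if $\psi$ is orthogonal to the trigonometric polynomials of degree less than $n$. We need the same
conclusion when the orthogonality is imposed on $\sin\psi$. The means are classical. We compare $\psi$ with the extremal zigzag
function (cf.\ H\"ormander's treatment \cite{Hor54} of Bohr's inequality) and use the standard argument for the Sturm--Hurwitz
theorem on sign changes \cite{Hur03}. The point is that such a comparison involves only signs, and these are unaffected by an
increasing function such as the sine.

\begin{lemma}\label{lem:Bohr}
 Let $n\in\N$, and let $\psi\colon\R\to[-\frac{\pi}{2},\frac{\pi}{2}]$ be $2\pi$-periodic with
 $\abs{\psi(t)-\psi(s)}\le L\abs{t-s}$ for all $s,t$. If $\sin\psi$ is orthogonal in $L^2(0,2\pi)$ to every trigonometric
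 polynomial of degree less than $n$, then
 \[
  \max\abs{\psi}\le\frac{\pi L}{2n}\,.
 \]
\end{lemma}

\begin{proof}
 Suppose that $M:=\max\abs{\psi}>\frac{\pi L}{2n}$. After a translation and a change of sign we have $\psi(0)=M$. Let $\tau$ be the
 function with $\tau(j\pi/n)=(-1)^jM$, $j\in\Z$, that is affine on each interval $I_j:=[j\pi/n,(j+1)\pi/n]$. Since
 $\sin\tau(t+\pi/n)=-\sin\tau(t)$, the Fourier coefficients of $\sin\tau$ with index $\abs{k}<n$ vanish, as do those of $\sin\psi$.

 The slopes of $\tau$ have modulus $2nM/\pi>L$, so $(-1)^j(\psi-\tau)$ is strictly increasing on $I_j$. Because $\abs{\psi}\le M$,
 it is nonpositive at the left end point and nonnegative at the right one. Thus it has exactly one zero $t_j\in I_j$, and
 \begin{equation}\label{eq:sign}
  \sign\bigl(\sin\psi(t)-\sin\tau(t)\bigr)=(-1)^j\sign(t-t_j)\,,\qquad t\in I_j\,.
 \end{equation}
 From $\psi(0)=\psi(2\pi)=M$ we get $t_0=0$ and $t_{2n-1}=2\pi$. Leave out these two zeros and put
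 \[
  p(t):=\prod_{k=1}^{2n-2}\sin\frac{t_k-t}{2}\qquad(p:=1\text{ if }n=1)\,.
 \]
 Grouping the factors in pairs shows that $p$ is a trigonometric polynomial of degree $n-1$. Let $t$ be an interior point of $I_j$,
 $0\le j\le 2n-1$. The factors with $k<j$ are negative at $t$, and those with $k>j$ are positive. Hence $p(t)$ has the sign
 $(-1)^{j-1}\sign(t_j-t)$ if $1\le j\le 2n-2$, and $p(t)>0$ if $j=0$ or $j=2n-1$. In every case this is the sign in
 \eqref{eq:sign}. Therefore
 \[
  \int_0^{2\pi}\bigl(\sin\psi(t)-\sin\tau(t)\bigr)p(t)\,\dd t>0\,,
 \]
 although both $\sin\psi$ and $\sin\tau$ are orthogonal to $p$. This is a contradiction.
\end{proof}

In our application, $\psi$ is essentially the latitude of a point that moves on the unit sphere of $\cH$ with speed at most $L$.
Bounding the rate of change of such an angle by the speed is familiar from the Mandelstam--Tamm inequality \cite{MT45}.

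\begin{proposition}\label{prop:arcsine}
 Let $A$ be any self-adjoint operator on $\cH$, let $B=A+W$ with $W$ bounded and self-adjoint, and let $\alpha,\beta\subset\R$ be
 Borel sets with $\dist(\alpha,\beta)\ge\delta>0$. Then
 \begin{equation}\label{eq:product}
  \arcsin\norm{\EE_A(\alpha)\EE_B(\beta)}\le\frac{\pi}{2}\,\frac{\norm{W}}{\delta}\,.
 \end{equation}
 If $\alpha\cup\beta$ contains the spectra of both $A$ and $B$, then also
 \begin{equation}\label{eq:difference}
  \arcsin\norm{\EE_A(\alpha)-\EE_B(\alpha)}\le\frac{\pi}{2}\,\frac{\norm{W}}{\delta}\,.
 \end{equation}
\end{proposition}

\begin{proof}
 For \eqref{eq:product} we have to show that $\arcsin\Re\langle y,x\rangle\le\frac{\pi}{2}\norm{W}/\delta$ whenever
 \[
  x\in\Ran\EE_B(\beta)\,,\quad\norm{x}=1\,,\qquad y\in\Ran\EE_A(\alpha)\,,\quad\norm{y}<1\,.
 \]
 By approximating $x$ and $y$, we may take $\alpha$ and $\beta$ to be bounded.

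 Fix $n\in\N$ and round down to integers by the functional calculus:
 \[
  A_n:=\lfloor nA/\delta\rfloor\,,\qquad B_n:=\lfloor nB/\delta\rfloor\,.
 \]
 These operators arise from $nA/\delta$ and $nB/\delta$ by subtracting operators between $0$ and $I$. They are thus self-adjoint on
 $\Dom(A)$, and
 \[
  \norm{B_n-A_n}\le L:=\frac{n\norm{W}}{\delta}+1\,.
 \]
 Consider
 \[
  u(t):=\ee^{-\ii tA_n}\ee^{\ii tB_n}x\,,\qquad
  g(t):=\Re\langle y,u(t)\rangle=\Re\langle\ee^{\ii tA_n}y,\ee^{\ii tB_n}x\rangle\,.
 \]
 The vector $y$ is a finite sum of eigenvectors of $A_n$ with eigenvalues $j=\lfloor n\lambda/\delta\rfloor$, $\lambda\in\alpha$,
 and $x$ is a finite sum of eigenvectors of $B_n$ with eigenvalues $k=\lfloor n\mu/\delta\rfloor$, $\mu\in\beta$. Since
 $\abs{\lambda-\mu}\ge\delta$ implies $\abs{j-k}\ge n$, the function $g$ is a trigonometric polynomial all of whose frequencies are
 integers of modulus at least $n$. Also, $\abs{g}\le\norm{y}<1$.

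 We have $u'(t)=\ii\ee^{-\ii tA_n}(B_n-A_n)\ee^{\ii tB_n}x$, so that $\norm{u'}\le L$. Moreover, $\norm{u}=1$ gives
 $\Re\langle u,u'\rangle=0$ and $\norm{y-gu}^2=\norm{y}^2-g^2$. Consequently,
 \[
  \abs{g'}=\abs{\Re\langle y-gu,u'\rangle}\le L\sqrt{1-g^2}\,.
 \]
 Hence $\psi:=\arcsin g$ satisfies $\abs{\psi'}\le L$, and Lemma \ref{lem:Bohr} yields
 \[
  \arcsin\Re\langle y,x\rangle=\psi(0)\le\frac{\pi}{2}\Bigl(\frac{\norm{W}}{\delta}+\frac1n\Bigr)\,.
 \]
 Letting $n\to\infty$ proves \eqref{eq:product}.

 For \eqref{eq:difference}, put $P:=\EE_A(\alpha)$ and $Q:=\EE_B(\alpha)$. The complementary projections are
 $P^\perp=\EE_A(\beta)$ and $Q^\perp=\EE_B(\beta)$. From $P-Q=PQ^\perp-P^\perp Q$ and Pythagoras' theorem we get
 $\norm{P-Q}\le\max\{\norm{PQ^\perp},\norm{P^\perp Q}\}$, and \eqref{eq:product} applies to both products.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
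\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}\label{sec:proof}

Following Davis and Kahan \cite[Section 7]{DK70}, we compare $A$ with its mirror image in the perturbed spectral subspace. As in
\cite[Section 2]{Seel14}, continuity then selects the right branch of the arcsine.

\begin{proof}[Proof of Theorem \ref{thm:main}]
 For $0\le s\le1$ set
 \[
  P:=\EE_A(\sigma)\,,\qquad Q_s:=\EE_{A+sV}\bigl(\cO_{d/2}(\sigma)\bigr)\,,\qquad\theta_s:=\arcsin\norm{P-Q_s}\,.
 \]
 The closed $\norm{V}$-neighbourhoods $\alpha$ of $\sigma$ and $\beta$ of $\Sigma$ are at least $d-2\norm{V}>0$ apart. By
 \eqref{eq:incl}, they cover $\spec(A+sV)$, and $Q_s=\EE_{A+sV}(\alpha)$. So \eqref{eq:difference}, applied to $A+rV$ and $A+sV$,
 shows that $s\mapsto Q_s$ is norm continuous. Hence $s\mapsto\theta_s$ is continuous, with $\theta_0=0$ and $\theta_1=\theta$.

 Fix $s$, and write $Q:=Q_s$ and $K:=2Q-I$. The self-adjoint unitary operator $K$ commutes with $A+sV$. It therefore preserves
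 $\Dom(A)$, and
 \[
  KAK=A+s(V-KVK)\,,\qquad\norm{s(V-KVK)}\le2\norm{V}\,.
 \]
 The operator $KAK$ has the same spectrum as $A$, and $\EE_{KAK}(\sigma)=KPK$. Thus \eqref{eq:difference}, now with the sets
 $\sigma$ and $\Sigma$, gives
 \begin{equation}\label{eq:mirror}
  \arcsin\norm{P-KPK}\le\frac{\pi\norm{V}}{d}<\frac{\pi}{2}\,.
 \end{equation}

 The operators $S:=P-Q$ and $C:=P+Q-I$ satisfy the standard identities $S^2+C^2=I$ and $SC=PQ-QP$, as one sees by multiplying out.
 It follows that $(P-KPK)K=2SC$ and $(SC)(SC)^*=S^2-S^4$. Since $\sin^2\theta_s=\norm{S}^2$ belongs to the spectrum of $S^2$, we
 obtain $\norm{SC}\ge\sin\theta_s\cos\theta_s$. With \eqref{eq:mirror}, this leads to
 \begin{equation}\label{eq:sin2}
  \sin2\theta_s\le\norm{P-KPK}\le\sin\frac{\pi\norm{V}}{d}<1\,,\qquad0\le s\le1\,.
 \end{equation}
 In particular, $\theta_s$ never equals $\frac{\pi}{4}$, so that $\theta_1<\frac{\pi}{4}$ by continuity. Now \eqref{eq:sin2} for
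 $s=1$ gives $2\theta\le\pi\norm{V}/d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
 The claims about $\kappa$ and $N$ are Lemma \ref{lem:N} below, and they include $N<\frac{\pi}{2}$ on $[0,\ccrit)$. In view of
 Theorem \ref{thm:main}, we only need $N(x)\ge\frac{\pi}{2}x$. The first, third, and fourth expressions in \eqref{eq:N} are
 \begin{equation}\label{eq:Nm}
  N_m(x):=\frac m2\arcsin\Bigl(\frac{\pi}{2}\bigl(1-(1-2x)^{1/m}\bigr)\Bigr)\,,\qquad m=1,2,3\,.
 \end{equation}
 Bernoulli's inequality $(1-2x)^{1/m}\le1-2x/m$ and $\arcsin z\ge z$, $0\le z\le1$, give $N_m(x)\ge\frac{\pi}{2}x$. On the
 remaining interval $(x_1,x_2)$ we have $\sin^2N(x)>\frac{4}{\pi^2+4}>\frac14$ and $x<\frac13$, whence
 $N(x)>\frac{\pi}{6}>\frac{\pi}{2}x$.
\end{proof}

The zigzag function from the proof of Lemma \ref{lem:Bohr} also shows that Theorem \ref{thm:main} cannot be improved.

\begin{remark}\label{rem:sharp}
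 Take $A=-\ii\frac{\dd}{\dd t}$ on $L^2(\R/2\pi\Z)$ with $\sigma=2\Z$ and $\Sigma=2\Z+1$, so that $d=1$. Then
 $\EE_A(\sigma)=\frac12(I+J)$, where $J$ is the translation by $\pi$. Given $0\le x<\frac12$, let $\varphi$ be the $2\pi$-periodic
 function with $\varphi(t)=x(\frac{\pi}{2}-\abs{t})$ for $\abs{t}\le\pi$, and let $V$ be the multiplication by $\varphi'$. Then
 $\norm{V}=x$ and $A+V=\ee^{-\ii\varphi}A\ee^{\ii\varphi}$. Since $\varphi(t+\pi)=-\varphi(t)$, we find
 \[
  \EE_{A+V}\bigl(\cO_{1/2}(\sigma)\bigr)=\ee^{-\ii\varphi}\EE_A(\sigma)\ee^{\ii\varphi}=\tfrac12\bigl(I+\ee^{-2\ii\varphi}J\bigr)\,.
 \]
 Hence $\sin\theta=\frac12\max\abs{1-\ee^{-2\ii\varphi}}=\max\abs{\sin\varphi}$, that is, $\theta=\frac{\pi}{2}x$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Properties of the function $N$}\label{app:N}

In \cite[Appendix A]{Seel18}, the uniqueness of $\kappa$ is obtained from a study of derivatives up to order four. In the variable
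$x$, one derivative is enough.

\begin{lemma}\label{lem:N}
 Equation \eqref{eq:kappa} has exactly one solution $\kappa$ in $(0,x_3]$, and it lies in $(x_2,x_3)$. The function $N$ is
 continuous and strictly increasing on $[0,\ccrit]$, with $N(0)=0$ and $N(\ccrit)=\frac{\pi}{2}$, and it is of class $C^1$ on
 $(0,\ccrit)\setminus\{\kappa\}$.
\end{lemma}

\begin{proof}
 With $a:=2/\pi$ one has
 \[
  1-2x_1=\frac{1-a^2}{1+a^2}\,,\qquad1-2x_2=(1-a^2)^2\,,\qquad1-2x_3=(1-a)^2\,.
 \]
 The functions $N_1$, $N_2$, $N_3$ from \eqref{eq:Nm} vanish at $0$ and are continuous and strictly increasing on
 $[0,\frac1\pi]$, $[0,x_3]$, and $[0,\ccrit]$, respectively, with $N_2(x_3)=N_3(\ccrit)=\frac{\pi}{2}$. In the interior of these
 intervals,
 \begin{equation}\label{eq:derivative}
  N_m'(x)=\frac{1}{(1-2x)\sqrt{q(w_m)}}\,,
 \end{equation}
 where $w_m:=(1-2x)^{-1/m}$ and $q(w):=a^2w^2-(w-1)^2$. For $0<x<x_3$ we have $w_2>w_3$ and
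 \[
  q(w_3)-q(w_2)=(w_2-w_3)\,h(x)\,,\qquad h(x):=(1-a^2)(w_2+w_3)-2\,.
 \]
 So $(N_2-N_3)'$ has the sign of the strictly increasing function $h$. At $x=x_2$ one has $w_3<w_2=(1-a^2)^{-1}$, whence
 $h(x_2)<0$. On the other hand, $N_2(x_3)=N_3(\ccrit)>N_3(x_3)$. Thus $N_2-N_3$ starts at $0$, strictly decreases up to a point
 beyond $x_2$, and then strictly increases to a positive value at $x_3$. It therefore has exactly one zero $\kappa$ in $(0,x_3]$,
 and $x_2<\kappa<x_3$.

 Let $G$ denote the second expression in \eqref{eq:N}. On the interval $(\frac{a^2}{2},\frac12)\supset[x_1,x_2]$,
 \[
  \sin^2G(x)=\frac{2x-a^2}{1-a^2}\,,\qquad G'(x)=\frac{1}{\sqrt{(2x-a^2)(1-2x)}}>0\,.
 \]
 Inserting $x_1$ and $x_2$ here and in \eqref{eq:Nm} and \eqref{eq:derivative} gives
 \begin{align*}
  G(x_1)&=\arctan a=N_1(x_1)\,, & G'(x_1)&=\frac{1+a^2}{a(1-a^2)}=N_1'(x_1)\,,\\
  G(x_2)&=\arcsin a=N_2(x_2)\,, & G'(x_2)&=\frac{1}{a(1-a^2)^{3/2}}=N_2'(x_2)\,.
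 \end{align*}
 Hence the four strictly increasing pieces of $N$ join continuously at $x_1$, $x_2$, and $\kappa$, and their derivatives match at
 $x_1$ and $x_2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
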